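\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[blow-up beyond one half]{Blow-up for a nonlocal transport beyond the exponent one half}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the one dimensional transport equation with Hilbert transform velocity and fractional dissipation of order $\gamma$, for which finite time blow-up is known when $\gamma<1/2$. We show that there is $\gamma_*>1/2$ such that blow-up from smooth compactly supported data occurs for every $0<\gamma<\gamma_*$. The proof constructs infinitely many self-similar profiles by gluing a travelling wave into a square root cusp. It also rules out an a priori $C^{1/2}$ bound.
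\end{abstract}
\maketitle

\section{Introduction and main results}

The subject of this paper is the formation of singularities for
\begin{align}\label{eq}
\begin{cases}
\theta_t+(\cH\theta)\theta_x=-\kappa\Lambda^\gamma\theta,\quad (t,x)\in(0,\infty)\times\bR,\\
\theta|_{t=0}=\theta_0.
\end{cases}
\end{align}
Here $\kappa\ge0$, the operator $\Lambda^\gamma$ has Fourier symbol $|\xi|^\gamma$, and
\[
\cH\theta(x)=\frac1\pi\operatorname{PV}\int_\bR\frac{\theta(y)}{x-y}\,dy .
\]
The maximum principle controls $\|\theta\|_\infty$. This norm is scale invariant when $\gamma=1$, so $\gamma<1$ is the supercritical range.

C\'ordoba, C\'ordoba and Fontelos \cite{CCF} proved blow-up for $\kappa=0$. For $\kappa>0$ and $\gamma\ge1$ smooth solutions are global \cite{CCF,Dong}. Li and Rodrigo \cite{LR08} proved blow-up for $\gamma<1/2$, and other proofs in the same range are given in \cite{K,SV,LR20}. All of them rest on weighted inequalities for the nonlinearity. The range $1/2\le\gamma<1$ is listed as open in these papers and, most recently, in \cite{Z}. Silvestre and Vicol \cite{SV} conjectured that vanishing viscosity solutions stay bounded in $C^{1/2}$, and they expected global regularity for $\gamma\ge1/2$. In the other direction, unstable self-similar profiles computed by Eggers and Fontelos \cite{EF} and by Wang et al.\ \cite{W} suggest blow-up up to $\gamma\approx0.62$ and $\gamma\approx0.68$. A computer-assisted proof for the first of these profiles is announced in \cite{W}; we are not aware that it has appeared.

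We give an analytic proof that $1/2$ is not the threshold.

\begin{thm}\label{main}
There is $\gamma_*\in(\frac12,1)$ with the following property. For every $0<\gamma<\gamma_*$ and $\kappa\ge0$ there is a nonnegative $\theta_0\in C_c^\infty(\bR)$ for which the solution of \eqref{eq} is smooth on a finite interval $[0,T)$ and
\[
\lim_{t\uparrow T}(T-t)\|\theta_x(t)\|_\infty\in(0,\infty).
\]
Moreover $\|\theta(t)\|_{C^\alpha}\to\infty$ as $t\uparrow T$ for every $\alpha\in(1-\gamma_*,1)$, in particular for $\alpha=1/2$.
\end{thm}

Taking $\kappa=0$ shows that the conjectured $C^{1/2}$ bound fails for general smooth data. Our $\gamma_*$ is not explicit, and we do not settle the whole range $\gamma<1$.

Put $\cH_0\phi(x)=\int_0^x\cH\phi'$. Inviscid self-similar solutions correspond to solutions of
\begin{align}\label{prof}
V\Theta'=h\Theta,\qquad V=y+\cH_0\Theta .
\end{align}
Fix an integer $N\ge4$. A \emph{profile} with exponent $h\in(0,1)$ is a nonzero solution $\Theta\in H^N_{\rm loc}(\bR)$ of \eqref{prof} such that $V'(0)>0$, $yV(y)>0$ for $y\ne0$, and $|\Theta^{(j)}(y)|\lesssim|y|^{h-j}$ for large $|y|$ and $j\le N$. Dissipation is of lower order along such a solution when $\gamma<1-h$, so we need a profile with $h<1/2$. For $h=1/2$, equation \eqref{prof} has the singular solution $1+\sgn(y-1)|y-1|^{1/2}$. We replace its cusp by a smooth travelling wave of width $\ell$. The tail of the wave oscillates in $\log|x|$, and this makes $h-\frac12$ take both signs as $\ell\to0$.

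Matching through an oscillating tail is a known device for the supercritical heat equation, see \cite{CRS}, and a similar tail occurs for the almost highest water wave \cite{LF}. Equation \eqref{eq} with $\kappa=0$ is, after differentiation, a member of the generalized Constantin--Lax--Majda family. For that family, travelling waves were constructed and identified numerically as inner profiles by Huang, Tong and Wang \cite{HTW}. The passage from a profile to a blow-up solution follows the finite codimension scheme of \cite{MRRS}; see \cite{HL} for the inviscid Constantin--Lax--Majda family.

In Section 2 we construct the wave, prove that it is nondegenerate, and show that its oscillating tail does not vanish. In Section 3 we invert the linearization at the cusp by the Mellin transform. In Section 4 we glue the two pieces. In Section 5 we add the dissipation and prove Theorem \ref{main}.

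\section{A travelling wave}

We write $D=x\partial_x$ and $\la x\ra=(1+x^2)^{1/2}$. We fix a smooth even cut-off $0\le\chi\le1$, equal to $1$ near $0$ and supported in $|x|\le\frac12$. Let $Z^k_b$ be the space of functions on $\bR\setminus\{0\}$ with finite norm
\[
\|u\|_{k,b}^2=\sum_{j\le k}\int_\bR|D^ju|^2|x|^{-2b-1}dx .
\]
Then $|D^ju|\lesssim|x|^b\|u\|_{j+1,b}$. For even or odd $u$ put $\hat u(\sigma)=\int_0^\infty u(x)x^{-\sigma-1}dx$. By Plancherel, $u\in Z_b^k$ means that $\la\sigma\ra^k\hat u\in L^2$ on the line $\re\sigma=b$, and $D$ becomes multiplication by $\sigma$.

The operator $\cH$ on $Z_b^k$ for $-1<b<0$, and $\cH_0$ on $Z^k_b$ for $0<b<1$, reverse parity. They multiply $\hat u$ by $-\tan\frac{\pi\sigma}2$ if $u$ is even and by $\cot\frac{\pi\sigma}2$ if $u$ is odd. After conjugation by $|x|^b$ they are convolutions in $\log|x|$, with kernels satisfying $|tK(t)|\lesssim e^{-c|t|}$. Hence $[\cH_0,\chi]$ is compact on $Z_b^0$, and for even $\zeta$
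\begin{align}\label{comm}
\|[\cH_0,\zeta]\|_{Z_b^k\to Z_b^k}\lesssim\sum_{j=1}^{k+1}\|D^j\zeta\|_\infty .
\end{align}
The operator $D+\frac12\sgn(x)\cH_0$ acts on odd and on even functions by the multipliers
\[
m_o(\sigma)=\sigma+\tfrac12\cot\tfrac{\pi\sigma}2,\qquad m_e(\sigma)=\sigma-\tfrac12\tan\tfrac{\pi\sigma}2 .
\]
Let $\tau>0$ be the root of $2\tau\tanh\frac{\pi\tau}2=1$.

\begin{lem}\label{symb}
(i) $\re m_o>0$ for $0<\re\sigma\le\frac32$. The zeros of $m_o$ in $|\re\sigma|<1$ are $\pm i\tau$, and they are simple.

(ii) The only zero of $m_e$ in $0<\re\sigma<1$ is a simple zero at $\frac12$. Also $m_e(\frac23)<0$, and $\arg m_e(\frac23+is)$ increases by $\frac{3\pi}2$ as $s$ runs from $0$ to $+\infty$.
\end{lem}
\begin{proof}
For (i), note that $m_o$ is odd, that $m_o(is)=i(s-\frac12\coth\frac{\pi s}2)$, and that
\[
\re m_o(b+is)=b+\frac{\sin\pi b}{2(\cosh\pi s-\cos\pi b)} .
\]
For (ii), write $m_e(\sigma)/\sigma=1-\frac2\pi\sum_{n=1,3,\dots}(n^2-\sigma^2)^{-1}$. This function is strictly decreasing on $(0,1)$ and vanishes at $\frac12$. It has negative imaginary part in the open first quadrant, and it tends to $1$ along vertical lines.
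\end{proof}

A travelling wave of the inviscid equation has constant flux: in the moving frame, its velocity $W$ and slope $\omega$ satisfy $W\omega=\text{const}$.

\begin{prop}\label{wave}
There is a smooth even function $W\ge W(0)=1$ such that
\begin{align}\label{W}
W'=\cH\omega,\qquad \omega=\frac1{2W}.
\end{align}
It satisfies $0<DW\le W$ for $x\ne0$, $|D^jW|\lesssim_jW$ for all $j$, and $|x|^{-1/2}W\to1$ as $|x|\to\infty$.
\end{prop}
\begin{proof}
\emph{Step 1: existence.} Let $\cG$ be the integral operator on $(0,\infty)$ with kernel $\frac1\pi\log|\frac{x+y}{x-y}|>0$. If $\omega\in L^4$ is even and nonincreasing on $(0,\infty)$, then for $x>0$ we have $\cH\omega=\cG(-\omega')\ge0$ and
\begin{align}\label{up}
\int_0^x\cH\omega=\frac1\pi\int_0^\infty\log\Bigl|1-\frac{x^2}{y^2}\Bigr|\,\omega(y)\,dy\le\frac2\pi\int_0^x\log\frac xy\;\omega(y)\,dy .
\end{align}
Let $0<\eta<1$. Consider the convex set of continuous even functions $W$, nondecreasing on $[0,\infty)$, with $1+\eta|x|\le W\le1+2|x|$. The map
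\[
W\mapsto1+\eta|x|+\int_0^x\cH\frac1{2W}
\]
preserves this set. It is continuous and compact for locally uniform convergence, because $\cH$ is bounded on $L^2$. By the Schauder--Tychonoff theorem it has a fixed point.

Put $P=1/(2W^2)$. On $(0,\infty)$ the fixed point satisfies $W'=\eta+\cG(PW')$. The kernel of $\cG$ is at least $\frac1\pi\log3$ on $[R/2,R]^2$, so
\[
\int_{R/2}^RW'\ge\frac{\log3}{2\pi}\,RP(R)\int_{R/2}^RW'.
\]
The integral is positive. Hence $W\gtrsim\la x\ra^{1/2}$ uniformly in $\eta$, and then \eqref{up} gives $W\le\eta|x|+C\la x\ra^{1/2}$. Since $\cH\omega$ is bounded in $L^4$, we can let $\eta\to0$ along a subsequence. We obtain a solution of \eqref{W} with $W\asymp\la x\ra^{1/2}$. Iterating \eqref{W} shows that all derivatives of $\omega$ and $W'$ are in $L^4$. Moreover
\begin{align}\label{ground}
W'=\cG(PW')>0\quad\text{on }(0,\infty).
\end{align}

\emph{Step 2: derivative bounds.} We use Lewy's continuation argument \cite{Lewy}. The function $\Phi(z)=\frac1\pi\int\frac{\omega(y)}{z-y}dy$ is holomorphic in the upper half plane, with boundary values $W'-i\omega$. In the open first quadrant $\re\Phi>0$ and $\im\Phi<0$. For $x>0$ solve
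\[
\partial_t\cW=i\Phi(x+it)-\frac1{2\cW},\qquad \cW|_{t=0}=W(x).
\]
The imaginary part of this equation shows that $\im\cW$ is positive and increasing for $t>0$. So the solution exists for all $t>0$, and the real part of the equation shows that $\re\cW>0$. The quantity $\Delta=\partial_x\cW-\Phi-\frac i{2\cW}$ vanishes at $t=0$ and satisfies $\partial_t\Delta=\Delta/(2\cW^2)$. Thus $\Delta=0$, and $\cW$ is a holomorphic function of $x+it$. By reflection, $W$ extends to a holomorphic map of the right half plane into itself. The Schwarz--Pick lemma gives $DW\le W$. Interior estimates for the bounded harmonic function $\arg\cW$ give $|D^j\log W|\lesssim1$ for $j\ge1$.

\emph{Step 3: the limit.} We use a monotonicity formula of Weiss type \cite{Weiss}. By Step 2 and the Phragm\'en--Lindel\"of principle, $|(z\partial_z)^j\Phi|\lesssim|z|^{-1/2}$ in the upper half plane. Write
\[
1+\re\int_0^z\Phi=e^{\xi/2}v(\xi,\vartheta),\qquad z=e^{\xi+i\vartheta},\quad \xi\ge0,\quad0\le\vartheta\le\tfrac\pi2 .
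\]
All derivatives of $v$ are bounded, $v(\xi,0)=e^{-\xi/2}W(e^\xi)\asymp1$, and
\[
v_{\xi\xi}+v_\xi+\tfrac14v+v_{\vartheta\vartheta}=0,\qquad v_\vartheta(\xi,0)=\frac1{2v(\xi,0)},\qquad v_\vartheta(\xi,\tfrac\pi2)=0 .
\]
Therefore
\[
\frac d{d\xi}\Bigl[\int_0^{\pi/2}\bigl(v_\xi^2+\tfrac14v^2-v_\vartheta^2\bigr)d\vartheta-\log v(\xi,0)\Bigr]=-2\int_0^{\pi/2}v_\xi^2\,d\vartheta .
\]
The bracket is bounded, so every limit of translates of $v$ as $\xi\to\infty$ is independent of $\xi$. Such a limit is a multiple of $\cos(\frac\vartheta2-\frac\pi4)$. The boundary condition forces its value at $\vartheta=0$ to be $1$.
\end{proof}

We keep the notation $P=1/(2W^2)$.

\begin{lem}\label{kernel}
If $z\in Z^0_{-2/3}$ satisfies $(\cH z)'=Pz$ on $\bR\setminus\{0\}$, then $z=0$.
\end{lem}
\begin{proof}
The even and odd parts can be treated separately. Since $|x|P\lesssim\min(1,|x|)$, we have $|x|Pz\in Z_b^0$ for $-\frac23\le b\le\frac13$.

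Let $z$ be even. Then $-\sigma\tan\frac{\pi\sigma}2\,\hat z=\widehat{|x|Pz}$, and a shift of contour gives $z\in Z^1_{-1/2}$. Multiply $x(\cH z)'=xPz$ by $Dz$ and integrate over $(0,\infty)$. With $\sigma=-\frac12+is$, Plancherel's identity gives
\[
\frac1{2\pi}\int_\bR\frac{|\sigma|^2|\hat z(\sigma)|^2}{\cosh\pi s}\,ds=\int_0^\infty x^2Pzz'\,dx=-\frac12\int_0^\infty(x^2P)'z^2\,dx .
\]
The right side is nonpositive because $DW\le W$. Hence $z=0$.

Let $z$ be odd. The operator $u\mapsto\cG(u/x)$ has multiplier $\sigma^{-1}\tan\frac{\pi\sigma}2$, so $z=\cG(Pz)$. By \eqref{ground}, $z_c=z-cW'$ solves the same equation for each $c\in\bR$, and
\[
\int_0^\infty PW'|z_c|\le\int_0^\infty PW'\,\cG(P|z_c|)=\int_0^\infty PW'|z_c|<\infty .
\]
Equality forces each $z_c$ to have one sign on $(0,\infty)$. Thus $z$ is a multiple of $W'$. But $W'\notin Z^0_{-2/3}$, since otherwise $W=O(|x|^{1/3})$ at infinity. Hence $z=0$.
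\end{proof}

For $\ell\ge0$ define
\[
W_\ell(x)=\ell^{1/2}W(x/\ell),\quad W_0=|x|^{1/2},\quad\omega_\ell=\frac1{2W_\ell},\quad\Theta_\ell=\int_0^x\omega_\ell,\quad E_\ell=(D-\tfrac12)\Theta_\ell .
\]
Then $W_\ell'=\cH\omega_\ell$, $\Theta_0=\sgn(x)|x|^{1/2}$, $E_0=0$ and $E_\ell=\ell^{1/2}E_1(x/\ell)$.

\begin{prop}[The tail]\label{tail}
All $D$-derivatives of $W-W_0$ and $\Theta_1-\Theta_0$ are bounded. The odd function $E_1$ belongs to $Z^k_{1/6}$ for all $k$. Its transform $\hat E_1$ continues meromorphically to $|\re\sigma|<\frac12$, with rapid decay as $|\im\sigma|\to\infty$. Its poles there are exactly $\pm i\tau$, and they are simple.
\end{prop}
\begin{proof}
Put $w=W-W_0$, $u=w-1$ and $\varphi=\Theta_1-\Theta_0$. Then $u=\cH_0\varphi$, and $u,\varphi\in Z^1_b+Z^1_{3/4}$ for each $b\in(0,\frac12)$. For $x>0$ we have $D\varphi=-W_0w/(2W)$, that is,
\[
D\varphi+\tfrac12u=g,\qquad g:=\frac{w^2}{2W}-\frac12=\frac w{2W}\,u-\frac{W_0}{2W}.
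\]
Thus $u=Bg$, where $B$ is the multiplier $(\frac12+\sigma\tan\frac{\pi\sigma}2)^{-1}$. By Lemma \ref{symb}, $B$ maps $Z^k_b$ to $Z_b^{k+1}$, consistently for $0<b<1$.

Fix $b\in(0,\frac12)$. Since $w/W\to0$ at infinity, we can write $w/(2W)=q_1+q_2$, where $\|q_1\|_\infty$ is small and $q_2$ is bounded with bounded support. Then $(1-Bq_1)u\in Z_b^0$. The Neumann series for $1-Bq_1$ converges on both $Z^0_b$ and $Z^0_b+Z^0_{3/4}$, so $u\in Z^0_b$. Iterating $u=Bg$ gives $u\in Z_b^k$ for all $k$.

Consequently $g+\frac12=O(|x|^{2b-1/2})$ at infinity for every $b>0$, while $g=O(|x|^{1/2})$ at zero. These bounds also hold for $D$-derivatives. So $\hat g+\frac1{2\sigma}$ is holomorphic in $|\re\sigma|<\frac12$, and $\hat g$ decays rapidly there. We have
\[
\hat\varphi=\frac{\hat g}{m_o},\qquad\hat u=\cot\tfrac{\pi\sigma}2\;\hat\varphi,\qquad\hat E_1=(\sigma-\tfrac12)\hat\varphi .
\]
Note that $\hat\varphi$ is regular at $0$, and that $\hat u$ has residue $-1$ there. Shifting the contour to $\re\sigma=-\frac13$ shows that $\varphi$ and $w$ are of the form $\re(\beta x^{i\tau})+O(x^{-1/3})$ for $x\ge1$, also after applying $D^j$. In each case $\beta$ is a multiple of $\hat g(i\tau)$.

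It remains to prove that $\hat g(i\tau)\ne0$. Suppose that it vanishes. Then $w=O(|x|^{-1/3})$ and $g+\frac12=O(|x|^{-7/6})$ at infinity. A further shift gives $D^jw=O(|x|^{-3/4})$. Hence $z=W-2DW=w-2Dw$ belongs to $Z^1_{-2/3}$. Differentiating $W_\ell'=\cH\omega_\ell$ at $\ell=1$ gives $(\cH z)'=Pz$. Since $z(0)=1$, this contradicts Lemma \ref{kernel}.
\end{proof}

\begin{lem}\label{inner}
The operator $A=D+xP\cH_0:Z^{N+1}_{2/3}\to Z^N_{2/3}$ has a bounded right inverse.
\end{lem}
\begin{proof}
It suffices to show that $A:Z^1_{2/3}\to Z^0_{2/3}$ is onto, since higher regularity follows from the equation. The coefficient $xP$ tends to $0$ at the origin and to $\frac12\sgn x$ at infinity. By Lemma \ref{symb}, both $D$ and $D+\frac12\sgn(x)\cH_0$ are invertible. Hence
\[
A\bigl(\chi D^{-1}+(1-\chi)(D+\tfrac12\sgn(x)\cH_0)^{-1}\bigr)=1+\text{compact},
\]
and $A$ has closed range. Suppose that $z\in Z^0_{-2/3}$ satisfies $\int zA\phi\,\frac{dx}x=0$ for all $\phi$. Taking $\phi=-\cH_0\psi$ with $\psi\in C_c^\infty(\bR\setminus\{0\})$ gives $(\cH z)'=Pz$. So $z=0$ by Lemma \ref{kernel}.
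\end{proof}

\section{Linearization at the cusp}

We now place the cusp at $x=0$, so that the zero of the velocity is at $x=-1$. For $\ell\ge0$ put
\[
V_\ell=W_\ell(1)x+W_\ell,\qquad a_\ell=\frac{V_\ell}{|x|+W_\ell},\qquad n_\ell=\frac x{|x|+W_\ell},
\]
\[
\cT_\ell(\phi,\ve,\delta)=V_\ell\phi'+\omega_\ell\cH_0\phi-\tfrac12\phi-\ve\Theta_\ell-\delta W_0,\qquad\ve,\delta\in\bR .
\]
Note that $V_\ell(-1)=0$. The function $a_0$ has a simple zero at $-1$, and $|a_0|\asymp1$ away from that point. We use the spaces
\[
Y=Z^N_{2/3},\quad X=\{\phi\in Y:a_0D\phi\in Y\},\quad Y_0=\{r:n_0r\in Y\}=Z^N_{1/6}+Z^N_{2/3},
\]
with their natural norms.

\begin{prop}\label{outer}
The map $\cT_0:X\times\bR^2\to Y_0$ is an isomorphism. Let $\Pi r$ denote the component $(\ve,\delta)$ of $\cT_0^{-1}r$. Then
\begin{align}\label{weak}
|\Pi r|\lesssim\|\chi r\|_{N,-1/3}+\|(1-\chi)r\|_{N,2/3},\qquad r\in Y_0 .
\end{align}
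Moreover there are real numbers $c_1,c_2\ne0$ and $\vartheta_0$ such that, as $\ell\to0$,
\begin{align}\label{osc}
\Pi E_\ell=\ell^{1/2}\bigl(c_1\cos(\tau\log\ell+\vartheta_0),\;c_2\sin(\tau\log\ell+\vartheta_0)\bigr)+O(\ell^{5/6}).
\end{align}
\end{prop}
\begin{proof}
Write $\cT_0(\phi,0,0)=(D-\frac12)\phi+M\phi$, where $M=W_0\partial_x+\omega_0\cH_0$. The operator $M$ maps $Z^{k+1}_{2/3}$ to $Z^k_{1/6}$. It reverses parity, multiplies the transform by $m_o$ or $m_e$, and shifts it by $\frac12$. If $f,g$ are the transforms of the odd and even parts of $\phi$, we are led to the system
\begin{align}\label{sys}
\begin{aligned}
(\sigma-\tfrac12)f(\sigma)+(m_eg)(\sigma+\tfrac12)&=\hat r_o(\sigma),\\
(\sigma-\tfrac12)g(\sigma)+(m_of)(\sigma+\tfrac12)&=\hat r_e(\sigma),
\end{aligned}
\qquad\re\sigma=\tfrac16 .
\end{align}
Here $r_o,r_e$ are the odd and even parts of $r$. We solve \eqref{sys} with $f,g$ meromorphic in $S=\{\frac16\le\re\sigma\le\frac23\}$, allowing a double pole at $\frac12$. Throughout, $s=\im\sigma$ and $\zeta=\frac16+it$.

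\emph{Step 1: factorization.} On $\re\sigma=\frac16$ let
\[
Q(\sigma)=\frac{\sigma(\sigma-\frac12)}{m_e(\sigma+\frac12)\,m_o(\sigma+1)} .
\]
By Lemma \ref{symb}, $Q$ has no zeros or poles on this line, $Q(\frac16)>0$, and $\arg Q$ changes by $\frac\pi2-\frac\pi2-\frac{3\pi}2-\frac\pi2=-2\pi$ as $s$ runs from $0$ to $+\infty$. Take the branch of $\log Q$ that is real at $s=0$. Then $\log Q(\bar\sigma)=\overline{\log Q(\sigma)}$, and
\[
\log Q=-2\pi i+\frac{-2+i}{is}+O(s^{-2}),\qquad s\to+\infty .
\]
For $\frac16<\re\sigma<\frac76$ define
\[
\Gamma(\sigma)=\frac12\int_\bR\log Q(\zeta)\,\bigl[\cot\pi(\zeta-\sigma)+i\sgn t\bigr]\,dt .
\]
By the Plemelj formula, the boundary values satisfy $\Gamma(\sigma+1)-\Gamma(\sigma)=\log Q(\sigma)$. The function $\cot\pi(\zeta-\sigma)+i\sgn(t-s)$ decays exponentially in $|t-s|$, and $\log Q$ is bounded with bounded derivative. So $\Gamma(\sigma)=i\int_0^s\log Q(\zeta)\,dt+O(1)$ uniformly in the strip. Thus $|e^\Gamma|\asymp e^{2\pi|s|}\la s\ra^{-2}$. Put
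\[
F(\sigma)=\frac{e^{\Gamma(\sigma)}}{\cos^2\pi\sigma\,\sin\pi\sigma},\qquad G(\sigma)=-\frac{(m_oF)(\sigma+\frac12)}{\sigma-\frac12}.
\]
In $S$, the functions $F$ and $G$ have no zeros and are real on the real axis. Their only pole is a double pole at $\frac12$, with real leading coefficients $F_2,G_2\ne0$. Away from this pole,
\begin{align}\label{size}
|F|\asymp|G|\asymp e^{-\pi|s|}\la s\ra^{-2}.
\end{align}
From $F(\sigma+1)=-Q(\sigma)F(\sigma)$ we get $(\sigma-\frac12)F(\sigma)=(m_eG)(\sigma+\frac12)$ on $\re\sigma=\frac16$. With $f=Fp$ and $g=Gq$, the system \eqref{sys} becomes
\begin{align}\label{pq}
p(\sigma)+q(\sigma+\tfrac12)=\rho_o(\sigma),\qquad q(\sigma)-p(\sigma+\tfrac12)=\rho_e(\sigma),
\end{align}
where $p,q$ are holomorphic in $S$ and
\[
\rho_o(\sigma)=\frac{\hat r_o(\sigma)}{(m_eG)(\sigma+\frac12)},\qquad\rho_e(\sigma)=-\frac{\hat r_e(\sigma)}{(m_oF)(\sigma+\frac12)} .
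\]

\emph{Step 2: existence.} First let $r\in C_c^\infty(\bR\setminus\{0\})$. By the Plemelj formula, \eqref{pq} is solved by
\begin{align*}
p(\sigma)&=\frac12\int_\bR\Bigl(\frac{\rho_o(\zeta)}{\sin\pi(\sigma-\zeta)}-\frac{\rho_e(\zeta)}{\cos\pi(\sigma-\zeta)}\Bigr)dt,\\
q(\sigma)&=\frac12\int_\bR\Bigl(\frac{\rho_o(\zeta)}{\cos\pi(\sigma-\zeta)}+\frac{\rho_e(\zeta)}{\sin\pi(\sigma-\zeta)}\Bigr)dt .
\end{align*}
Consider the operators taking $\la t\ra^N\hat r_o$ and $\la t\ra^N\hat r_e$ to $\la s\ra^Nf$ and $\la s\ra^Ng$ on a vertical line in $S$, away from the pole. The part $|s-t|\le1$ is a truncated Cauchy integral with comparable weights, so it is bounded on $L^2$. For $|s-t|\ge1$, \eqref{size} bounds the kernels by a multiple of
\[
\la s\ra^{N-2}\la t\ra^{1-N}e^{-\pi(|s|+|s-t|-|t|)} .
\]
This is at most $\la t\ra^{-1}$ for $|t|\ge|s|$, and $O(e^{-|s-t|})$ for $|t|\le|s|$. By the inequalities of Hardy and Young, the operators are bounded on $L^2$, uniformly over the lines.

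Let $\phi$ and $\tilde\phi$ be the inverse transforms of $(f,g)$ on $\re\sigma=\frac23$ and on $\re\sigma=\frac16$. Then \eqref{sys} says that $(D-\frac12)\tilde\phi+M\phi=r$. The residue theorem gives
\begin{align}\label{res}
\phi-\tilde\phi=(\ve\log|x|+c)\Theta_0+(\delta\log|x|+c')W_0,
\end{align}
with $\ve=F_2\,p(\frac12)$, $\delta=G_2\,q(\frac12)$ and constants $c,c'$. Applying $D-\frac12$ yields $\cT_0(\phi,\ve,\delta)=r$. We have $\|\phi\|_Y+|\ve|+|\delta|\lesssim\|r\|_{N,1/6}$, and the equation then bounds $a_0D\phi$ in $Y$. By density we can solve for all $r\in Z^N_{1/6}$. If $r\in Z^N_{2/3}$, we first subtract $\phi_1=(D-\frac12)^{-1}r\in Z^{N+1}_{2/3}$, which leaves the right side $-M\phi_1\in Z^N_{1/6}$.

\emph{Step 3: uniqueness.} Let $\cT_0(\phi,\ve,\delta)=0$, and put $\tilde\phi=-(D-\frac12)^{-1}M\phi\in Z^N_{1/6}$. Then $\phi-\tilde\phi$ has the form \eqref{res}, and
\[
\phi-(1-\chi)(\phi-\tilde\phi)=\tilde\phi+\chi(\phi-\tilde\phi)\in Z^N_{1/6}\cap Z^N_{2/3}.
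\]
Thus $f,g$ continue to $S$ with at most a double pole at $\frac12$, and $p,q$ solve \eqref{pq} with zero right side. These relations extend $p$ to an entire function with $p(\sigma+1)=-p(\sigma)$, so that $p=\sum_{n\text{ odd}}p_ne^{i\pi n\sigma}$. By \eqref{size}, $e^{-\pi|s|}p$ is square integrable over a period strip. This forces every $p_n$ to vanish. Hence $\phi=0$ and $\ve=\delta=0$.

\emph{Step 4: the functional $\Pi$.} For $r\in Z^N_{1/6}$, Step 2 gives
\[
\Pi r=\frac1{2i}\int_{\re\zeta=1/6}(\Psi_o\hat r_o+\Psi_e\hat r_e)\,d\zeta,
\]
where
\begin{align*}
\Psi_o(\zeta)&=\frac1{(m_eG)(\zeta+\frac12)}\Bigl(\frac{F_2}{\cos\pi\zeta},\frac{G_2}{\sin\pi\zeta}\Bigr),\\
\Psi_e(\zeta)&=\frac1{(m_oF)(\zeta+\frac12)}\Bigl(\frac{F_2}{\sin\pi\zeta},-\frac{G_2}{\cos\pi\zeta}\Bigr).
\end{align*}
In $S$, the functions $m_eG$ and $m_oF$ have no zeros, and both have a pole at $\frac12$. So $\Psi_o,\Psi_e$ are holomorphic and $O(\la\zeta\ra)$ for $-\frac13\le\re\zeta\le\frac16$. Shifting the contour to $\re\zeta=-\frac13$ for the function $\chi r$ proves \eqref{weak}.

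Finally, $E_\ell$ is odd and $\hat E_\ell(\zeta)=\ell^{1/2-\zeta}\hat E_1(\zeta)$. By Proposition \ref{tail}, the same shift crosses only the poles $\pm i\tau$. For some complex $\beta\ne0$ it gives
\[
\Pi E_\ell=\re\Bigl[\beta\ell^{1/2-i\tau}\Bigl(\frac{F_2}{\cosh\pi\tau},\frac{G_2}{i\sinh\pi\tau}\Bigr)\Bigr]+O(\ell^{5/6}),
\]
which is \eqref{osc}.
\end{proof}

\section{The gluing}

In this section, pointwise bounds for functions built from $W_\ell$ and $\Theta_\ell$ are understood to hold also for their $D$-derivatives. By Propositions \ref{wave} and \ref{tail}, $W_\ell\asymp(|x|+\ell)^{1/2}$ and
\begin{align}\label{close}
|W_\ell-W_0|+|\Theta_\ell-\Theta_0|+|x|\,|\omega_\ell-\omega_0|\lesssim\ell^{1/2}.
\end{align}

\begin{lem}\label{glue}
For small $\ell>0$ the operator $n_\ell\cT_\ell:X\times\bR^2\to Y$ has a right inverse $R_\ell$, which is uniformly bounded and strongly continuous in $\ell$.
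\end{lem}
\begin{proof}
We have $n_\ell\cT_\ell(\cdot,0,0)=a_\ell D+n_\ell\omega_\ell\cH_0-\frac12n_\ell$. On $|x|\le\ell^{1/3}$ its coefficients differ by $O(|x|/W_\ell)=O(\ell^{1/6})$ from those of
\[
A_\ell=D+(xP)(x/\ell)\,\cH_0 .
\]
On $|x|\ge\ell^{2/3}$ they differ by $O(\ell^{1/6})$ from the coefficients for $\ell=0$, by \eqref{close}. Since $a_\ell(-1)=0$, it follows that
\begin{align}\label{al}
a_\ell=a_0\bigl(1+O(\ell^{1/6})\bigr)\quad\text{on }\bR\setminus\{0\}.
\end{align}
The operator $A_\ell$ is conjugate to $A$ by a dilation. So Lemma \ref{inner} gives right inverses $A_\ell^{-1}$ that are uniformly bounded and strongly continuous in $\ell$.

Choose $\chi_1,\chi_2$, fixed smooth functions of $\log|x|/\log\ell$, with $\chi_1^2+\chi_2^2=1$, with $\chi_1$ supported in $|x|\le\ell^{1/3}$, and with $\chi_2$ supported in $|x|\ge\ell^{2/3}$. Given $r\in Y$, put
\[
\phi_1=A_\ell^{-1}(\chi_1r),\qquad(\phi_2,\ve,\delta)=(n_0\cT_0)^{-1}(\chi_2r),\qquad\phi=\chi_1\phi_1+\chi_2\phi_2 .
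\]
The commutators of $\chi_i$ with $D$ and $\cH_0$ have norm $O(|\log\ell|^{-1})$ on $Y$, by \eqref{comm}. The functions $n_\ell\Theta_\ell-\chi_2n_0\Theta_0$ and $n_\ell W_0-\chi_2n_0W_0$ tend to $0$ in $Y$ by dominated convergence, since they are $O(\min(|x|,|x|^{1/2}))$. Consequently
\[
\|n_\ell\cT_\ell(\phi,\ve,\delta)-r\|_Y\le o(1)\|r\|_Y\qquad\text{as }\ell\to0,
\]
and a Neumann series gives $R_\ell$.
\end{proof}

\begin{thm}\label{profiles}
For each $N\ge4$ there is a constant $c\ne0$ such that, for all large integers $n$, there is a profile with $V'(0)=\frac12+o(1)$ and exponent
\[
h_n=\frac12+(c+o(1))(-1)^ne^{-\pi n/(2\tau)} .
\]
\end{thm}
\begin{proof}
For $\phi\in X$ write
\[
\psi=\cH_0\phi,\qquad\mu=W_\ell(1)+\psi(-1),\qquad\tilde\psi=\psi+x\psi(-1).
\]
Then $\tilde\psi(-1)=0$ and $\mu x+W_\ell+\psi=V_\ell+\tilde\psi$. We shall solve
\begin{align}\label{nl}
(\mu x+W_\ell+\psi)(\omega_\ell+\phi')=(\tfrac\mu2+\ve)(\Theta_\ell+\phi)+\tfrac12+\delta W_0
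\end{align}
for all small $\ell$, and then choose $\ell$ so that $\delta=0$. Since $W_\ell\omega_\ell=\frac12$, equation \eqref{nl} is equivalent to
\begin{align}\label{nl2}
\cT_\ell(\phi,\ve,\delta)=-\mu E_\ell-\tilde\psi\phi'+\bigl(\ve+\tfrac{\mu-1}2\bigr)\phi .
\end{align}

\emph{Step 1: the fixed point.} We have $\|E_\ell\|_{Y_0}\lesssim\|E_\ell\|_{N,1/6}\lesssim\ell^{1/3}$ and $|\mu-1|\lesssim\ell^{1/2}+\|\phi\|_X$. Multiplication by $n_\ell$ is uniformly bounded from $Y_0$ to $Y$. We claim that
\[
\|\tilde\psi_1\phi_2'\|_{Y_0}\lesssim\|\phi_1\|_X\|\phi_2\|_X .
\]
Indeed,
\[
n_0\tilde\psi_1\phi_2'=\Bigl(\frac{\psi_1}{|x|+W_0}+\psi_1(-1)n_0\Bigr)D\phi_2 .
\]
Away from $-1$ the claim follows from $|x|^{2/3}\le|x|+W_0$ and $Z^N_0\cdot Y\subset Y$. Near $-1$, apply the Leibniz rule to $\tilde\psi_1\phi_2'$. The term $\tilde\psi_1\phi_2^{(N+1)}$ is in $L^2$ because $|\tilde\psi_1|\lesssim|x+1|$. In every other term both factors have order at most $N$, and one of them is bounded.

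Substitute $(\phi,\ve,\delta)=R_\ell r$ in \eqref{nl2} and multiply by $n_\ell$. We obtain a fixed point equation for $r$, which is a uniform contraction on a small ball in $Y$. Its solution depends continuously on $\ell$, and
\[
\|\phi\|_X+|\ve|+|\delta|\lesssim\ell^{1/3}.
\]

\emph{Step 2: the parameters.} Rewrite \eqref{nl2} as $\cT_0(\phi,\ve,\delta)=-E_\ell+r_1+r_2$, where
\begin{align*}
r_1&=(1-\mu)E_\ell-\tilde\psi\phi'+\bigl(\ve+\tfrac{\mu-1}2\bigr)\phi,\\
r_2&=-(V_\ell-V_0)\phi'-(\omega_\ell-\omega_0)\psi+\ve(\Theta_\ell-\Theta_0).
\end{align*}
By Step 1, $\|r_1\|_{Y_0}\lesssim\ell^{2/3}$. The equation shows that $r_2\in Y_0$. By \eqref{close}, and because $V_\ell-V_0$ vanishes at $-1$,
\[
\|\chi r_2\|_{N,-1/3}+\|(1-\chi)r_2\|_{N,2/3}\lesssim\ell^{1/2}(\|\phi\|_X+|\ve|)\lesssim\ell^{5/6}.
\]
Proposition \ref{outer} now gives
\[
(\ve,\delta)=-\ell^{1/2}\bigl(c_1\cos(\tau\log\ell+\vartheta_0),\;c_2\sin(\tau\log\ell+\vartheta_0)\bigr)+O(\ell^{2/3}).
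\]
By continuity, $\delta$ vanishes at points $\ell_n$ with $\tau\log\ell_n+\vartheta_0=-\pi n+o(1)$. At these points $h_n=\frac12+\ve/\mu$ has the stated asymptotics.

\emph{Step 3: the profile.} For $\ell=\ell_n$, $h=h_n$ and $y=x+1$, put
\[
\Theta(y)=\frac1\mu\Bigl(\Theta_\ell+\phi+\frac1{2\mu h}\Bigr)(x),\qquad V(y)=\frac1\mu(V_\ell+\tilde\psi)(x).
\]
Since $\frac23>\frac12$, both functions are in $H^1_{\rm loc}(\bR)$. They satisfy $V(0)=0$ and $V'=1+\cH\Theta'$, so \eqref{nl} becomes \eqref{prof}. We have \eqref{al} and $|\tilde\psi|\lesssim\ell^{1/3}|a_0|(|x|+W_\ell)$. Hence $yV>0$ for $y\neq0$, and $V'(0)=V_0'(-1)+o(1)=\frac12+o(1)$.

Near $y=0$ the function $\Theta$ is in $H^N$. Elsewhere, including at $y=1$, it is smooth: iterate $\Theta'=h\Theta/V$ and use that $\cH$ is pseudolocal. At infinity $y/V=1+O(|y|^{-1/3})$, together with $N-1$ derivatives $y\partial_y$. Integrating and differentiating $\Theta'/\Theta=h/V$ gives $|\Theta^{(j)}|\lesssim|y|^{h-j}$ for $j\le N$.
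\end{proof}

\section{Blow-up with dissipation}

Let $\Theta$ be any profile such that
\begin{align}\label{hyp}
h<\tfrac12,\qquad(N-\tfrac52)V'(0)>h .
\end{align}
Put $k=N-2$ and $\Omega=\Theta'$. Since $h<\frac12$, both $\Omega$ and $V'-1=\cH\Omega$ belong to $H^{k+1}(\bR)$. Also $(V\Omega)'=h\Omega$. The linearization of this equation is
\[
\cA f=-(Vf)'+hf-(\Omega v)',\qquad v=\int_0^y\cH f,
\]
and we note that $|v|\le|y|^{1/2}\|f\|_2$.

\begin{lem}\label{lin}
Let $j\in\{k-1,k\}$. Then $\cA$ generates a strongly continuous semigroup on $H^j(\bR)$, with domain $\{f\in H^j:Vf'\in H^j\}$. There is a positive function $\rho\in C^2$, with $\rho'$ compactly supported, such that for the equivalent norm $\|f\|_j^2=\int f^2+\rho^{2j+1}(f^{(j)})^2$ one has
\[
\la\cA f,f\ra_j\le-2c\|f\|_j^2+\la K_jf,f\ra_j,
\]
where $c>0$ and $K_j$ is compact on $H^j$.
\end{lem}
\begin{proof}
The operator $f\mapsto-(Vf)'$ generates transport by the flow of $V$, and the other terms are bounded on $H^j$. Compactly supported $H^{k+1}$ functions form a core.

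Choose $b<\min(1,V'(0))$ with $(k-\frac12)b>h$. The set $\{V'\le b\}$ is compact and does not contain $0$. Take $\zeta\in C_c^\infty(\bR\setminus\{0\})$ with $0\le\zeta\le1$ and $\zeta=1$ on this set. Define $\rho$ by $\rho'/\rho=\zeta(V'-b)/V$. Then
\[
V'-V\rho'/\rho=(1-\zeta)V'+\zeta b\ge b .
\]
With $g=f^{(j)}$, the Leibniz rule gives
\[
(\cA f)^{(j)}=-Vg'+\bigl(h-(j+1)V'\bigr)g-\Omega\cH g+Kf .
\]
Here $K:H^j\to L^2$ is compact, since its terms have lower order and decaying coefficients. The term $\Omega\cH g$ contributes a compact quadratic form, because $\cH$ is skew and $[\rho^{2j+1}\Omega,\cH]$ is compact on $L^2$. Up to compact forms, $\la\cA f,f\ra_j$ therefore equals
\[
(h-\tfrac12)\int f^2+\int\Bigl(h-(j+\tfrac12)\bigl(V'-V\rho'/\rho\bigr)\Bigr)\rho^{2j+1}g^2 .
\]
Both coefficients are bounded above by negative constants.
\end{proof}

We shall use the following result on quasi-compact semigroups \cite[Section V.3]{EN}. Suppose that a generator is a compact perturbation of the generator of an exponentially decaying semigroup. Then there is a finite rank projection $\cP$, commuting with the semigroup, such that the semigroup decays exponentially on $\ker\cP$ and the generator has spectrum in $\{\re\lambda\ge0\}$ on $\operatorname{Ran}\cP$. By Lemma \ref{lin}, this applies to $\cA$ on $H^{k-1}$.

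We also use the standard local theory for \eqref{eq}, which follows from energy estimates (see \cite{Dong} and the last section of \cite{LR20}). For $\theta_0\in C_c^\infty$ the solution is continuous in time with values in every $H^j$. It depends on the data in a locally Lipschitz way from $H^{j+1}$ to $H^j$, and it can be continued as long as $\|\theta_x\|_{H^1}$ stays bounded. The function $x\theta_x$ also remains in every $H^j$, as one sees by differentiating the family of solutions $\lambda^{\gamma-1}\theta(\lambda^\gamma t,\lambda x)$ at $\lambda=1$.

\begin{thm}\label{stab}
Let $\Theta$ be a profile satisfying \eqref{hyp}, let $0<\gamma<1-h$, and let $\kappa\ge0$. There are a nonnegative $\theta_0\in C_c^\infty(\bR)$, a time $T<\infty$ and a curve $x_*(t)$ such that the solution of \eqref{eq} is smooth on $[0,T)$ and, as $t\uparrow T$,
\[
(1-h)(T-t)\,\theta_x\Bigl(t,\;x_*(t)+(1-t/T)^{\frac1{1-h}}y\Bigr)\longrightarrow\Theta'(y)\quad\text{in }H^{N-2}(\bR).
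\]
\end{thm}
\begin{proof}
Let $\epsilon>0$ be small. The substitution $\theta\mapsto\lambda\theta(\lambda t,x)$ replaces $\kappa$ by $\lambda\kappa$ and preserves the conclusion. So we may assume that $\kappa\le\epsilon^2$. Put $T=1/(1-h)$ and $e^{-(1-h)s}=1-t/T$. Let $\dot x_*=\cH\theta(t,x_*)$ with $x_*(0)=0$, and define $f$ by
\[
\Omega(y)+f(s,y)=e^{-(1-h)s}\theta_x(t,x_*(t)+e^{-s}y).
\]
Then $f$ lies in the domain of $\cA$ on $H^k$, and
\[
f_s=\cA f+\mathcal N,\qquad\mathcal N=-(vf)'-\nu\Lambda^\gamma(\Omega+f),\qquad\nu=\kappa e^{-(1-h-\gamma)s}.
\]

\emph{Step 1: two estimates.} Let $\cR=(\lambda_0-\cA)^{-1}$ on $H^{k-1}$, with $\lambda_0$ large. Since $v(0)=0$ and $V'(0)>0$, the function $g=vf/V$ satisfies $\|g\|_{k-1}\lesssim\|f\|_k^2$. Now $(vf)'=(Vg)'$ differs from $-\cA g$ by a bounded operator applied to $g$, and $\cR\cA$ is bounded. Hence
\begin{align}\label{low}
\|\cR\mathcal N\|_{k-1}\lesssim\|f\|_k^2+\nu(1+\|f\|_k).
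\end{align}
The same bound holds for $\cP\mathcal N=(\lambda_0-\cA)\cP\cR\mathcal N$.

Next, integration by parts gives $|\la(vf)',f\ra_k|\lesssim\|f\|_k^3$. The pointwise inequality $2u\Lambda^\gamma u\ge\Lambda^\gamma(u^2)$ of \cite{CC} and the boundedness of $\Lambda^\gamma(\rho^{2k+1})$ give $\la\Lambda^\gamma f,f\ra_k\ge-C\|f\|_k^2$. Since $K_k$ is compact and $\cR$ is injective, Ehrling's lemma gives $\la K_kf,f\ra_k\le c\|f\|_k^2+C\|\cR f\|_{k-1}^2$. Therefore
\begin{align}\label{high}
\frac12\frac d{ds}\|f\|_k^2\le-c\|f\|_k^2+C\bigl(\|\cR f\|_{k-1}^2+\|f\|_k^3+\nu\|f\|_k+\nu\|f\|_k^2\bigr).
\end{align}
Fix $\eta>0$ such that $2\eta\le\min(c,1-h-\gamma)$ and $\|e^{s\cA}(1-\cP)\|\lesssim e^{-2\eta s}$ on $H^{k-1}$. Choose an inner product on $\operatorname{Ran}\cP$ for which $(\cA\xi,\xi)\ge-\frac\eta2|\xi|^2$.

\emph{Step 2: the data.} Derivatives of $C_c^\infty$ functions are dense in $H^{k-1}$. So there is a linear map $J:\operatorname{Ran}\cP\to C_c^\infty$ with $\cP(J\xi)'=\xi$. For a suitable constant $C_0$ and large $L$, the function $\chi(y/L)(\Theta+C_0L^h)$ is nonnegative, and its derivative is $O(L^{h-1/2})$-close to $\Omega$ in $H^k$. Mollifying it, we get a nonnegative $\theta_*\in C_c^\infty$ with $\|\theta_*'-\Omega\|_k\le\epsilon^2$ and $\theta_*\ge1$ on the supports of all $J\xi$. For $\xi\in\operatorname{Ran}\cP$ with $|\xi|\le\epsilon$, take
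\[
\theta_0=\theta_*+J\bigl(\xi-\cP(\theta_*'-\Omega)\bigr).
\]
Then $\theta_0\ge0$, $\cP f(0)=\xi$ and $\|f(0)\|_k\lesssim\epsilon$.

\emph{Step 3: trapping.} We claim that $\|f\|_k\le C_1\epsilon e^{-\eta s}$ as long as $|\cP f|\le\epsilon e^{-\eta s}$. Assume the claimed bound with $2C_1$ on an initial interval. By \eqref{low},
\[
\|\cR\mathcal N\|_{k-1}\lesssim(1+C_1^2)\epsilon^2e^{-2\eta s}.
\]
Duhamel's formula for $(1-\cP)\cR f$ then gives $\|\cR f\|_{k-1}\le C\epsilon e^{-\eta s}$, and \eqref{high} gives $\|f\|_k\le C'\epsilon e^{-\eta s}$. If $\epsilon$ is small in terms of $C_1$, the constant $C'$ does not depend on $C_1$. Choosing $C_1>C'$ proves the claim. In particular the solution exists as long as $|\cP f|\le\epsilon e^{-\eta s}$.

At the first time when $|\cP f|=\epsilon e^{-\eta s}$ we have
\[
\frac12\frac d{ds}\bigl(e^{2\eta s}|\cP f|^2\bigr)\ge\frac\eta2\epsilon^2-C\epsilon^3>0 .
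\]
Suppose that this time $s(\xi)$ is finite for every $|\xi|\le\epsilon$. Then it is continuous in $\xi$, and it vanishes for $|\xi|=\epsilon$. The map $\xi\mapsto e^{\eta s(\xi)}\cP f(s(\xi))$ would be a retraction of the ball onto its boundary, which is impossible. So for some $\xi$ the solution exists for all $s\ge0$, and $\|f(s)\|_k\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $N=4$ in Theorem \ref{profiles}, and choose $n$ large with $c(-1)^n<0$. Then $h=h_n<\frac12$ and \eqref{hyp} holds. Put $\gamma_*=1-h$ and apply Theorem \ref{stab}. It gives
\[
(T-t)\|\theta_x(t)\|_\infty\to\frac{\|\Theta'\|_\infty}{1-h}.
\]
Let $d=(1-t/T)^{1/(1-h)}$, and fix $y$ with $\Theta(y)\ne\Theta(0)$. For $t$ near $T$ we have $|\theta(t,x_*+dy)-\theta(t,x_*)|\asymp d^h$. Hence $\|\theta(t)\|_{C^\alpha}\gtrsim d^{h-\alpha}\to\infty$ for every $\alpha>h$.
\end{proof}

\subsection{Further remarks}
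The most natural remaining question is whether blow-up occurs for every $\gamma<1$. We neither prove nor disprove this. The exponents in Theorem \ref{profiles} converge to $1/2$, and we do not claim that $\gamma_*$ reaches the numerical values of \cite{EF,W}. On the other hand, Theorem \ref{stab} requires no information about unstable eigenvalues. Any smooth profile with exponent $h<1/2$ satisfies \eqref{hyp} for large $N$, and so yields blow-up for all $\gamma<1-h$.

The solutions constructed here are built on monotone profiles, and the data are selected by a topological argument. Theorem \ref{main} therefore makes no assertion about generic data, or about the even data decreasing on $(0,\infty)$ that were studied in \cite{CCF,SV}.

\end{document}
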